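# A Rigorous Bound on the Critical Concentration for Néel Order in Site-Diluted 2D Heisenberg Antiferromagnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** The pinned-loop method and a multiscale argument are used to study the ground state of the spin-$S$ square-lattice Heisenberg antiferromagnet with a concentration $x$ of nonmagnetic impurities. Néel long-range order is proved for every $x$ below the exact percolation threshold $x_{\rm p}$, provided that $S\ge C\ln^2[1/(x_{\rm p}-x)]$. The critical concentration therefore obeys $x_{\rm p}-e^{-c_0\sqrt S}\le x_{\rm c}(S)\le x_{\rm p}$. As $S\to\infty$, the staggered magnetization divided by $S$ tends to the density of the infinite cluster. No approximation is made, and reflection positivity is not used. The constant $C$ is absolute but very large, so small spins such as $S=1/2$ are not covered.

**Keywords:** nonmagnetic impurity, Néel order, critical concentration, percolation threshold, loop representation, stable polynomial

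## 1. Introduction

Dilution weakens a layered antiferromagnet in two ways. It enhances quantum fluctuations, and at $x_{\rm p}\approx0.41$ it breaks the square lattice into finite clusters. In ${\rm K_2Mn}_{1-x}{\rm Mg}_x{\rm F_4}$ ($S=5/2$) the order survives up to $x_{\rm p}$. Early data on diluted ${\rm La_2CuO_4}$ ($S=1/2$) suggested a smaller critical concentration [1], but later neutron scattering found order up to the threshold there too [2].

A heuristic estimate shows what to expect at large spin. The infinite cluster is two-dimensional beyond the percolation length $\xi$, which is a power of $1/(x_{\rm p}-x)$. On shorter scales it is at worst a chain, whose spin-wave reduction of the moment is of order $\ln\xi$. The order should thus survive when $S\gg\ln\xi$. We shall prove this at the cost of a second logarithm.

Yasuda and Oguchi [3] treated the problem by spin-wave theory and the coherent potential approximation. They obtained $x_{\rm c}=0.303$ for $S=1/2$, and order up to their approximate threshold $0.5$ for $S\ge1$. Quantum Monte Carlo simulations [4,5] and numerical spin-wave theory [6] have since indicated that $x_{\rm c}=x_{\rm p}$ for all $S$. For the pure lattice, order has been proved for $S\ge1$ [7] and recently for $S=1/2$ [8]. These proofs need reflection positivity, which random impurities destroy. On percolation clusters, phase transitions have been proved for the classical XY model [9]. We know of no earlier proof of order for the diluted quantum antiferromagnet, for any $S$ and any $x>0$.

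Here we prove that, with an absolute constant $c_0>0$,

$$x_{\rm p}-e^{-c_0\sqrt S}\le x_{\rm c}(S)\le x_{\rm p}.\tag{1}$$

We build on the pinned-loop method, introduced in ref. [10] and developed in ref. [11] for the pure ferromagnet in three or more dimensions. The estimates (6) and (9), the identity (10), and the idea of a downward induction on pins with sparse test sets come from those works. We reprove what we need. Three steps are new:

- For the antiferromagnet, imaginary time becomes a third direction of an electrical network with conductances of order $S$.
- The network estimate tolerates quenched vacancies on all scales.
- A single spin replaces the pinned boundary or external field, so we bound the zero-field correlation function directly.

In §2 we set up the loop representation and the network. In §3 we prove order on any graph that contains a suitable skeleton. In §4 we find such a skeleton in the diluted lattice and obtain eq. (1). Section 5 gives a summary and discussion.

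## 2. Pinned-loop theory of a diluted 2D Heisenberg antiferromagnet

With the exchange integral as the unit of energy, the Hamiltonian is

$$H=\sum_{\langle u,v\rangle}\sigma_u\sigma_v\,\mathbf S_u\cdot\mathbf S_v\tag{2}$$

on an $L\times L$ box with free boundaries. The $\sigma_u$ are independent, equal to $0$ with probability $x$ and to $1$ otherwise. Let $\langle\cdot\rangle$ be the limit $\beta\to\infty$ of the Gibbs state $\langle\cdot\rangle_\beta$. The order parameter, averaged over impurities, is

$$m_L^2=L^{-4}\sum_{u,v}(-1)^{u+v}\big[\sigma_u\sigma_v\langle\mathbf S_u\cdot\mathbf S_v\rangle\big]_{\rm av}.\tag{3}$$

We define $x_{\rm c}(S)$ as the supremum of those $x_0$ for which $\liminf_L m_L^2>0$ whenever $0\le x<x_0$. Until §4 the impurities are fixed, and "site" means occupied site. The letter $C$ denotes absolute constants.

We use a discrete-time form of the loop representation [12]. Put $s=2S$, and realize each spin as the symmetric subspace of $s$ spins $1/2$, called *lines*. Let $|+\rangle=|{\uparrow}\rangle$, $|-\rangle=|{\downarrow}\rangle$ on even sites, and $|+\rangle=|{\downarrow}\rangle$, $|-\rangle=-|{\uparrow}\rangle$ on odd sites. The exchange operator of two lines on neighboring sites is then $\frac14-\frac12|\chi\rangle\langle\chi|$, where $|\chi\rangle=|{+}{+}\rangle+|{-}{-}\rangle$.

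Let $\tau=1/(256s)$ and $p=\tau/(2N)$, and let $\beta$ be a large multiple of $\tau$. Up to a constant factor, $e^{-\tau H}$ is the limit $N\to\infty$ of $N$ sweeps. Each sweep applies the *gate* $(1-p)+p|\chi\rangle\langle\chi|$ once to every such pair of lines. The time interval from $t\tau$ to $(t+1)\tau$ is *slab* $t$. At each time $t\tau$ we insert on every site a *mixer*, the average of the $s!$ permutations of its lines. All estimates below are uniform in $N$ and $\beta$.

Gates and mixers cut the lines into *legs*. We orient the legs upward in time on even sites and downward on odd sites. With probability $p$ a gate is *switched*, which means that it joins its two lower legs and joins its two upper legs. Otherwise both lines go straight. In either case the gate is a bijection from its incoming to its outgoing legs. A mixer is a uniformly random bijection.

These independent choices $\omega$, with law $P$, define a permutation $\pi$ of all legs. The trace is a sum over signs $\pm$ that are constant on the cycles of $\pi$.

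The $s$ legs entering the mixer of $u$ at time $t\tau$ form the *bundle* $(u,t)$. Let $T$ be a set of legs, called *pins*, and let $\nu_T$ be the number of cycles avoiding $T$. Conditioning the pins to be $+$ gives the law

$$P_T(\omega)=\Xi_T^{-1}\,2^{\nu_T(\omega)}P(\omega),\tag{4}$$

with normalization $\Xi_T$ and expectation $E_T$. Under $P_T$ we call a leg *loose* if its cycle avoids $T$, and *tied* otherwise. The set of loose legs is $\mathcal L$.

Let $T_0$ be the bundle $(v,0)$. Pinning it fixes $(-1)^vS_v^z=S$. By rotation invariance and the Wigner–Eckart theorem, the mean of $S_u^z$ given $S_v^z$ is $S_v^z\langle\mathbf S_u\cdot\mathbf S_v\rangle_\beta/[S(S+1)]$. On the other hand, a tied leg contributes $1/2$ to $(-1)^uS_u^z$, and a loose leg has mean zero. Hence

$$(-1)^{u+v}\langle\mathbf S_u\cdot\mathbf S_v\rangle_\beta=S(S+1)\lim_{N\to\infty}\frac1s\sum_{y\in(u,0)}P_{T_0}(y\notin\mathcal L).\tag{5}$$

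In particular, the left side lies between $0$ and $S(S+1)$. It vanishes unless $u$ and $v$ are in the same cluster.

Two bounds follow directly from eq. (4). Changing one gate merges two cycles or splits one, and so changes $\nu_T$ by at most one. Therefore

$$P_T(i\text{ prescribed gates are all switched})\le(2p)^i.\tag{6}$$

If a set $A$ of legs is tied, then pinning it changes neither $\nu_T$ nor $\mathcal L$. Since $\Xi_{T\cup A}\le\Xi_T$, any set $D$ of legs satisfies

$$P_T(D\subset\mathcal L,\ A\cap\mathcal L=\emptyset)\le P_{T\cup A}(D\subset\mathcal L).\tag{7}$$

We next bound the probability that $D$ is loose. A polynomial is *stable* if it has no zero with all variables in the open upper half-plane. Identifying variables, differentiating, and setting a variable to a real value give a stable polynomial or zero [13]. Let $\pi_T(y)$ be the next pin after $y$ on its cycle, and consider

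$$F_T=\sum_\omega P(\omega)\,2^{\nu_T}\prod_{y\in T}(\lambda_y+\mu_{\pi_T(y)}).\tag{8}$$

If every leg is pinned, $F_T$ factorizes over mixers and gates. A mixer factor is symmetric and multiaffine in the $\mu$'s. By the Grace–Walsh–Szegő theorem [13] it equals $\prod_i(\lambda_i+\mu)$ for some $\mu$ in the upper half-plane, so it is nonzero. A gate factor is

$$(\lambda_1+\mu_2)(\lambda_2+\mu_2)\,[(1-p)g(\lambda_1)+p\,g(\lambda_2)],\qquad g(\lambda)=\frac{\lambda+\mu_1}{\lambda+\mu_2}.$$

It is nonzero because $g$ maps the upper half-plane into a disc that excludes $0$.

To remove a pin $y$, set $\lambda_y=\mu_y=\zeta$ and take the coefficient of $\zeta$. This turns $(\lambda_{y'}+\zeta)(\zeta+\mu_{y''})$ into $\lambda_{y'}+\mu_{y''}$. If $y$ was the only pin on its cycle, it gives a factor $2$ instead. The result is $F_{T\setminus\{y\}}$, so every $F_T$ is stable.

Let $D$ be nonempty and disjoint from $T$. Put $T'=T\cup D$ and $X=\#\{y\in D:\pi_{T'}(y)\in D\}$. Differentiate $F_{T'}$ in all $\lambda_y$ with $y\in T$. Then set $\lambda=0$, $\mu=1$ on $T$, and $\mu=\zeta$ on $D$. This shows that $E_{T'}\zeta^X$ has only real zeros. Thus $X$ is distributed as a sum of $|D|$ independent Bernoulli variables, and $P_{T'}(X=|D|)\le(E_{T'}X/|D|)^{|D|}$ by the arithmetic–geometric mean inequality.

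If the cycles through $D$ avoid $T$, then $X=|D|$. Also $\nu_T\le\nu_{T'}+|D|$ and $\Xi_T\ge\Xi_{T'}$. We obtain

$$P_T(D\subset\mathcal L)\le\big(2E_{T'}X/|D|\big)^{|D|}.\tag{9}$$

To compute $E_{T'}X$, we condition under $P_{T'}$ on $\mathcal L$ and on the restriction of $\pi$ to $\mathcal L$. Let $\tilde P$ be $P$ conditioned on this restriction alone. It is still a product law: a gate with a loose leg is frozen, the other gates are unchanged, and each mixer is uniform on its tied legs. Let $V$ be the set of tied legs outside $T'$. Since $\nu_{T'}$ is now fixed, the conditional law is $\tilde P$ given the event $G$ that $V$ contains no cycle.

Let $\Pi$ be the matrix of $\pi$ on the tied legs. Its mean $Q$ under $\tilde P$ is doubly stochastic. The mean of every minor of $\Pi$ is the same minor of $Q$. By independence it suffices to check this for one gate or mixer. For a gate, the determinant is affine in the switching indicator. For a mixer, minors of order at least two have mean zero, and the mean matrix has rank at most one.

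Now $\det(1-\Pi_{VV})=\mathbf 1_G$, because $\Pi_{VV}$ is nilpotent on $G$, while the rows of a cycle in $V$ sum to zero. Hence $\det(1-Q_{VV})=\tilde P(G)>0$. For $y,y'\in T'$ the same argument and the Schur formula give

$$\det\begin{pmatrix}\Pi_{yy'}&\Pi_{yV}\\-\Pi_{Vy'}&1-\Pi_{VV}\end{pmatrix}=\mathbf 1_G\,\mathbf 1\{\pi_{T'}(y)=y'\}.$$

Averaging and dividing, we get

$$\tilde P\big(\pi_{T'}(y)=y'\mid G\big)=Q_{yy'}+Q_{yV}(1-Q_{VV})^{-1}Q_{Vy'}.\tag{10}$$

This is the probability that the Markov chain $Q$, started at $y$, first returns to $T'$ at $y'$.

From now on all pins are legs of bundles. Let $R$ be the chain $Q$ observed only on the tied legs of bundles; it is again doubly stochastic. Let $h=1$ on $D$ and $h=0$ on $T$. Elsewhere let $h$ be the probability of reaching $D$ before $T$.

The function $f=Rh$ takes values in $[0,1]$ and equals $h$ outside $T'$. Because of the mixers, it depends only on the bundle. Equation (10) gives

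$$E_{T'}X=E_{T'}\sum_{y\in D}f(y).\tag{11}$$

Double stochasticity gives

$$\sum_y(h(y)-f(y))^2+\sum_{y,y'}R_{yy'}(f(y)-h(y'))^2=2\sum_yh(y)(h(y)-f(y))\le2|D|.\tag{12}$$

Writing $f(y)-f(y')=[f(y)-h(y')]+[h(y')-f(y')]$, we deduce

$$\sum_{y\in T'\setminus D}f(y)^2\le2|D|,\qquad\sum_{y,y'}R_{yy'}(f(y)-f(y'))^2\le4|D|.\tag{13}$$

It remains to bound the conductances in eq. (13) from below. Call the bundle $(u,t)$ *sound* if it has at most $s/4$ loose legs and at most $s/4$ gates of $u$ in slab $t$ are switched. A mixer has equally many loose inputs and outputs. So if $(u,t)$ is sound, at least $s/2$ lines of $u$ are tied throughout slab $t$. Call these lines *clear*.

A gate between two clear lines is not frozen. A frozen gate on a clear line is not switched, since otherwise all four of its legs would be tied. The chain therefore goes straight at each gate of a clear line with probability at least $1-p$. A line meets at most $4sN$ gates in a slab, and $(1-p)^{8sN}\ge1/2$.

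The total weight $\sum_{y\in b,\,y'\in b'}R_{yy'}$ from a bundle $b$ to a bundle $b'$ is found by starting one walker on each tied output of the mixer of $b$. Suppose that both bundles are sound.

- Between $(u,t)$ and $(u,t+1)$, in the direction of orientation, straight passages along clear lines give weight at least $s/4$.
- From $(u,t)$ to $(u',t)$, with $u$ even and $u'$ a neighbor, the walker can go up a clear line, switch once, and come down a clear line. This gives weight at least $(s/2)^2Np/2=2^{-12}s$.

We call pairs of bundles of these two kinds *links*. Then eq. (13) gives

$$\sum_{\text{links }\{b,b'\}\text{ with sound ends}}(f(b)-f(b'))^2\le2^{14}|D|/s.\tag{14}$$

## 3. Multiscale theory of a diluted 2D Heisenberg antiferromagnet

Fix $M=3000$. A *skeleton* with integer parameters $w,n\ge2$ is a nonempty family of connected sets of sites $\Gamma_z$, indexed by $z\in\mathcal Z\subset\{0,\dots,M^n-1\}^2$, with three properties.

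1. The graph diameter of $\Gamma_z$ is at most $w$, and $w\le|\Gamma_z|\le w^2$.
2. The sets $\Gamma_z$ and $\Gamma_{z'}$ intersect when $z$ and $z'$ are nearest neighbors. No site lies in more than four of the sets.
3. If an $M$-adic square of side at least $M$ meets $\mathcal Z$, then at most one of its $M^2$ subsquares misses $\mathcal Z$.

We shall show that the spins in $\Gamma=\bigcup_z\Gamma_z$ are ordered once $S$ exceeds a multiple of $\ln^2w$, uniformly in $n$. We take $\beta\ge(M^nw+3)\tau$.

For $z\in\mathcal Z$ and $0\le t<M^n$, the *cell* $(z,t)$ consists of the bundles $(u,t')$ with $u\in\Gamma_z$ and $tw\le t'\le(t+1)w$. A cell has at most $w^4$ bundles. A bundle lies in at most eight cells, and adjacent cells share a bundle.

A cell $c$ is *good* if all its bundles are sound, and *bad* otherwise. For a good cell, let $\mathcal E(c)$ be the sum of $(f(b)-f(b'))^2$ over its links. For a bad cell put $\mathcal E(c)=0$. By eq. (14), $\sum_c\mathcal E(c)\le C|D|/s$.

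Take two bundles $b,b'$ of a good cell $(z,t)$. By property 1, a shortest path between their sites extends to a tree in $\Gamma_z$ with $w$ or $w+1$ sites. The walk around this tree has $2w-2$ or $2w$ steps. It uses each edge twice and each site at most five times.

The walk pulls $f$ back to a rectangular grid of that length and of height $w$, with energy at most $5\mathcal E(c)$. The resistance between any two points of such a grid is at most $C\ln w$, as follows from its expansion in cosine modes. Hence

$$(f(b)-f(b'))^2\le C\ln w\;\mathcal E(c).\tag{15}$$

For larger scales we use a hierarchy with at most one defect per block, a device familiar from percolation theory [14]. A *block* of level $j$ is an $M$-adic cube of side $M^j$ in the indices $(z,t)$ whose projection meets $\mathcal Z$. Its *children* are its subblocks of level $j-1$. They fill an $M\times M\times M$ array, apart from at most one missing column in the time direction. A block of level $j\ge1$ is good if at most one child is bad. Put $\mathcal E(U)=\sum_{c\in U}\mathcal E(c)$.

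In a good block, delete from each of the three coordinate ranges the value taken by the bad child. Delete from the two spatial ranges also the value taken by the missing column. Call the remaining sets $I_1,I_2,I_3$; each has at least $M-2$ elements. An axis-parallel line whose two fixed coordinates lie in these sets consists of good children.

For a good cell, let $f_c$ be the value of $f$ at one fixed bundle of the cell. For a good block $U$, define $f_U$ recursively as the average over the children in $I_1\times I_2\times I_3$. Then good blocks $U,U'$ of level $j$ that share a face satisfy

$$(f_U-f_{U'})^2\le C\ln w\;16^{-j}\,[\mathcal E(U)+\mathcal E(U')].\tag{16}$$

For $j=0$ this follows from eq. (15). For the inductive step, number the axes so that the blocks are adjacent along the first. Choose independently and uniformly $i\in I_1\times I_2\times I_3$, $i'\in I_1'\times I_2'\times I_3'$, $g_2\in I_2\cap I_2'$ and $g_3\in I_3\cap I_3'$. Consider the path of five straight segments

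$$i\to(i_1,g_2,i_3)\to(i_1,g_2,g_3)\to(i_1',g_2,g_3)\to(i_1',g_2,i_3')\to i'.$$

It runs through good children and has at most $6M$ steps. It uses any given step with probability at most $5/(M-4)^2$, and each child has at most six neighbors. By the Cauchy–Schwarz inequality, the coefficient in eq. (16) is multiplied at each level by at most $180M/(M-4)^2<1/16$. This proves eq. (16).

The good children of a good block $U$ are connected, since they form a cube with at most one column and one further point removed. So if $U$ has level $j$, each good child $U'$ obeys $(f_{U'}-f_U)^2\le C\ln w\,16^{-j}\mathcal E(U)$.

Call a cell $c$ *safe* if the blocks $U_0=c,U_1,\dots,U_n$ containing it are all good, and write $f_*=f_{U_n}$ for the value of the top block. Any bundle $b$ of a safe cell then satisfies

$$|f(b)-f_*|\le C\sqrt{\ln w}\sum_{j=0}^n4^{-j}\mathcal E(U_j)^{1/2}.$$

Let $Y$ be a set of legs, each assigned to a cell that contains its bundle. We call $Y$ *$K$-sparse* if at most $K4^j$ of its legs are assigned to any block of level $j$. A leg is called safe when its cell is. For such a set, the sum of $\mathcal E(U_j)^{1/2}$ over $y\in Y$ is at most $[\,|Y|K4^j\sum_c\mathcal E(c)]^{1/2}$. Therefore, with an absolute constant $C_1$,

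$$\sum_{y\in Y\text{ safe}}|f(y)-f_*|\le C_1\big(K|Y||D|\ln w/s\big)^{1/2}.\tag{17}$$

We now show that bad cells are rare. Fix $0<\varepsilon\le10^{-22}$, and set

$$a_0=2^{16},\quad\delta=\frac1{8a_0},\quad a_1=\lceil4/\varepsilon^2\rceil,\quad k=\lceil\log_2(64w^4/\varepsilon^2)\rceil,\quad K=\max(2a_1,a_0k).\tag{18}$$

Then $M^6\varepsilon\le1/2$ and $500\varepsilon\le\delta^2$. We assume

$$s\ge2K,\qquad3C_1(K\ln w/s)^{1/2}\le\varepsilon.\tag{19}$$

Both conditions hold if $S\ge C(\varepsilon)\ln^2w$.

Fix $v\in\Gamma_{z_0}$, and let $T_0$ be the bundle $(v,0)$. With so few pins a macroscopic cycle may be loose, and this event must be treated separately. Consider the $4^n$ integers $0\le t<M^n$ whose digits in base $M$ all lie in $\{0,1,2,3\}$. For these $t$ we call $(v,tw)$ a *reference bundle* and assign its legs to the cell $(z_0,t)$. A block of level $j$ receives at most $4^j$ reference bundles. Let $\varphi$ be the fraction of all reference legs that are loose.

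Call a set of cells *thin* if at most $2^j$ of them lie in any block of level $j$. We claim that, for every pin set $T\supset T_0$ and every nonempty thin set $B$,

$$P_T(\varphi>\delta)\le\varepsilon,\tag{20}$$

$$P_T(\varphi\le\delta,\ \text{all cells of }B\text{ are bad})\le\varepsilon^{|B|}.\tag{21}$$

There are finitely many legs, so we may argue by downward induction on $T$. Assume that both claims hold for every pin set $T'$ strictly containing $T$. For the maximal pin set this assumption is empty.

A bad block of level $j$ contains a thin set of $2^j$ bad cells, found by choosing two bad children repeatedly. There are at most $M^{6(2^j-1)}$ possible such sets. Thus every cell $c$ obeys

$$P_{T'}(c\text{ is not safe})\le\varepsilon+\varepsilon\sum_{j\ge0}(M^6\varepsilon)^{2^j-1}\le3\varepsilon.\tag{22}$$

Let $D\ne\emptyset$ and $A$ be $K$-sparse sets with $|A|=a|D|$ and $a\ge1$. We estimate the $P_T$-probability that $D$ is loose and $A$ is tied. It is zero if $D$ meets $T\cup A$. Otherwise we apply §2 with $T\cup A$ in place of $T$. The set $T'=T\cup A\cup D$ then satisfies eq. (22).

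With $P_{T'}$-probability at least $1-6\varepsilon$, at least half of $A$ is safe. On this event, the average of $f$ over the safe part of $A$ is at most $2/\sqrt a$, by the first bound in eq. (13). Equations (17) and (19), applied to that part, give $f_*\le2/\sqrt a+\sqrt2\,\varepsilon/3$. Applied to $D$, they give

$$\sum_{y\in D\text{ safe}}f(y)\le(2/\sqrt a+\varepsilon)|D|.$$

The unsafe legs of $D$ contribute at most $3\varepsilon|D|$ to eq. (11). The exceptional event contributes at most $6\varepsilon|D|$. From eqs. (7) and (9) we obtain

$$P_T(D\subset\mathcal L,\ A\cap\mathcal L=\emptyset)\le\big(4/\sqrt a+20\varepsilon\big)^{|D|}.\tag{23}$$

To prove eq. (20), let $D$ consist of two distinct reference legs. Let $A$ consist of $2a_1$ legs of $T_0$, which are always tied. By eq. (23), both legs of $D$ are loose with probability at most $(22\varepsilon)^2$. Hence $E_T\varphi^2\le484\varepsilon^2+1/s\le485\varepsilon^2\le\varepsilon\delta^2$, and eq. (20) follows.

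To prove eq. (21), we treat the two causes of badness separately. Take a thin set of $d\ge1$ cells, so that $d\le2^n$, and prescribe one *witness* bundle in each cell.

First consider the event that $\varphi\le\delta$ and every witness has more than $s/4$ loose legs. We sample two sets $D$ and $A$, independently of each other and of $\omega$.

- For $D$, draw $k$ legs for each cell uniformly from its witness, never repeating a leg. At most $8k\le s/8$ legs are drawn from one bundle. On our event, $D$ is therefore loose with probability at least $8^{-kd}$.
- For $A$, draw $d$ distinct reference bundles uniformly, and then $a_0k\le s/2$ distinct legs uniformly from each. On our event, at least half of the reference bundles have at most $2\delta s$ loose legs. Since $d\le4^n/4$, the set $A$ is tied with probability at least $4^{-d}(1-4\delta)^{a_0kd}\ge4^{-d}2^{-kd}$.

Both sets are always $K$-sparse, and $|A|=a_0|D|$. For $a=a_0$ the right side of eq. (23) is at most $32^{-kd}$. Averaging over $D$ and $A$, we find that our event has probability at most

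$$4^d\,16^{kd}\,32^{-kd}=(4\cdot2^{-k})^d.$$

Next consider the event that every witness has more than $s/4$ switched gates. There are $d'\ge d/8$ distinct witnesses. They involve at most $4s^2Nd'$ gates, of which at least $i=\lceil sd'/8\rceil$ are switched. Since $4s^2Nd'\cdot2p=sd'/64\le i/8$, eq. (6) bounds the probability by

$$\frac{(i/8)^i}{i!}\le(e/8)^i\le2^{-sd/64}\le2^{-kd}.$$

After summing over at most $w^{4d}$ choices of witnesses, each of the two bounds is at most $(\varepsilon/4)^{2d}$. If all cells of $B$ are bad, at least half of them are bad for the same cause. The left side of eq. (21) is therefore at most $2\cdot2^{|B|}(\varepsilon/4)^{|B|}\le\varepsilon^{|B|}$. This closes the induction.

Finally, use eq. (23) with $T=T_0$. Let $D$ be one leg of $(u,0)$, where $u\in\Gamma$, and let $A$ consist of $a_1$ legs of $T_0$. That leg is loose with probability at most $22\varepsilon$. Inserting this in eq. (5) and letting $\beta\to\infty$, we conclude that $S\ge C(\varepsilon)\ln^2w$ implies

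$$(-1)^{u+v}\langle\mathbf S_u\cdot\mathbf S_v\rangle\ge(1-22\varepsilon)S(S+1)\qquad\text{for all }u,v\in\Gamma.\tag{24}$$

## 4. Critical concentration of a diluted 2D Heisenberg antiferromagnet

Regard the box as part of the infinite diluted lattice. Let $\theta=\theta(x)$ be the probability that a given lattice point belongs to the infinite occupied cluster, and put $\Delta=x_{\rm p}-x>0$.

Divide the plane into $\ell\times\ell$ *tiles*. A tile is *ringed* if an occupied circuit surrounds it within the concentric $3\ell\times3\ell$ square. This fails only if a path of impurities, with diagonal steps allowed, crosses the annulus between the two squares. We use Kesten's power-law bounds on the percolation probability and the correlation length [15] in the following form. There are $c_1,\gamma>0$ such that, for all $0\le x<x_{\rm p}$ and $\ell\ge1$,

$$\theta\ge c_1\Delta^\gamma,\qquad{\rm Prob}(\text{a tile is not ringed})\le C\ell\,e^{-c_1\Delta^\gamma\ell}.\tag{25}$$

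To a ringed tile we attach the occupied component, within its $3\ell$ square, of its outermost circuit. This component contains every site of the tile that belongs to the infinite cluster.

The circuits of two adjacent ringed tiles intersect. They cannot lie outside each other, because the tiles are adjacent. Neither can enclose the other, because each leaves the other's $3\ell$ square.

Group the tiles into $r\times r$ arrays indexed by $z$, with $r=162\ell^2$. An array is *complete* if all its tiles are ringed. In that case let $\Gamma_z$ be the union of their components. It is connected, its diameter is at most $w=18r\ell^2$, and

$$w=r^2/9\le|\Gamma_z|\le9r^2\ell^2\le w^2.$$

It extends at most $\ell$ beyond its array. Properties 1 and 2 of a skeleton therefore hold for complete arrays.

An array is incomplete with probability $q\le C\ell^5e^{-c_1\Delta^\gamma\ell}$. For $\ell\ge\Delta^{-2\gamma}$ we have $\Delta^\gamma\ell\ge\sqrt\ell$ and $\theta\ge c_1/\sqrt\ell$. Hence there is an integer $\ell_0$ with $1/\varepsilon\le\ell_0\le C(\varepsilon)\Delta^{-2\gamma}$ such that $q^{1/4}\le\varepsilon\theta$ for all $\ell\ge\ell_0$.

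For large $L$, choose the largest $n$ with $162\ell_0^3M^n+2\ell_0\le L$. Then choose the largest $\ell$ with $162\ell^3M^n+2\ell\le L$. We have $\ell_0\le\ell\le M\ell_0$, and so

$$\ln w\le C(\varepsilon)\ln(1/\Delta).$$

The box holds $M^n\times M^n$ arrays with a margin of width $\ell$. They cover at least $(1-8\varepsilon)L^2$ lattice points.

Call a single index $z$ *regular* if its array is complete. Call a larger $M$-adic square regular if at most one of its subsquares is irregular. Let $\mathcal Z$ consist of those $z$ for which all $M$-adic squares containing $z$, of sides $1,M,\dots,M^n$, are regular. Then property 3 holds.

An irregular square of side $M^j$ contains one of at most $M^{4(2^j-1)}$ sets of $2^j$ incomplete arrays. In each such set, at least a quarter of the indices have the same pair of parities, and the corresponding arrays are independent. Thus

$${\rm Prob}(z\notin\mathcal Z)\le\sum_{j\ge0}M^{4(2^j-1)}q^{2^j/4}\le2\varepsilon\theta.$$

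A site of the infinite cluster lies in $\Gamma$ whenever the index of its array lies in $\mathcal Z$. With $\Gamma=\emptyset$ when $\mathcal Z=\emptyset$, it follows that $[\,|\Gamma|\,]_{\rm av}\ge(1-10\varepsilon)\theta L^2$. All terms of eq. (3) are nonnegative. So for $S\ge C(\varepsilon)\ln^2(1/\Delta)$, eq. (24) and Jensen's inequality give

$$m_L^2\ge(1-22\varepsilon)(1-10\varepsilon)^2\,\theta^2S(S+1).$$

For the upper bound, let $\theta_\rho$ be the probability that a point is connected to sup-distance $\rho$. Two points more than $2\rho$ apart are connected with probability at most $\theta_\rho^2$, and $\theta_\rho\to\theta$ as $\rho\to\infty$. By eq. (5), $\limsup_Lm_L^2\le\theta^2S(S+1)$ for all $x$ and $S$. We have proved the following.

**Theorem.** *For every $\eta>0$ there is a constant $C_\eta$ such that, if $0\le x<x_{\rm p}$ and $S\ge C_\eta\ln^2[1/(x_{\rm p}-x)]$, then*

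$$(1-\eta)\,\theta(x)^2S(S+1)\le\liminf_{L\to\infty}m_L^2\le\limsup_{L\to\infty}m_L^2\le\theta(x)^2S(S+1).\tag{26}$$

Taking $\eta=1/2$ and $c_0=C_{1/2}^{-1/2}$ gives order for all $x\le x_{\rm p}-e^{-c_0\sqrt S}$. For $x>x_{\rm p}$ we have $\theta=0$, so there is no order. This is eq. (1).

## 5. Summary and Discussion

We have proved that the randomly diluted square-lattice Heisenberg antiferromagnet has a Néel-ordered ground state at every concentration below $x_{\rm p}$, once the spin is large enough. Any quantum disordered phase below the threshold is confined to a window of width $e^{-c_0\sqrt S}$.

Equation (26) also fixes the size of the order. The staggered magnetization divided by $S$ tends to $\theta(x)$ as $S\to\infty$. The approximation of ref. [3] gives $1-x$ in this limit, which also counts the spins in finite clusters.

The bound (24) holds for each impurity configuration and each pair of skeleton sites, whatever the graph looks like outside the skeleton. It also holds for arbitrary exchange integrals between $1/2$ and $1$. In that case $p$ depends on the bond, and only the constant in eq. (14) has to be doubled.

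Two questions are left open. Our constants are far too large to reach $S=1/2$ or $S=5/2$. Nor have we proved the exact equality $x_{\rm c}=x_{\rm p}$ for any fixed $S$. The window in eq. (1) arises because eq. (15) treats the cluster as a chain on scales below the percolation length. Closing it would require the branching of the critical cluster to be used as well.

## References

1. S-W. Cheong et al.: Phys. Rev. B **44** (1991) 9739.
2. O. P. Vajk, P. K. Mang, M. Greven, P. M. Gehring and J. W. Lynn: Science **295** (2002) 1691.
3. C. Yasuda and A. Oguchi: J. Phys. Soc. Jpn. **68** (1999) 2773.
4. K. Kato, S. Todo, K. Harada, N. Kawashima, S. Miyashita and H. Takayama: Phys. Rev. Lett. **84** (2000) 4204.
5. A. W. Sandvik: Phys. Rev. B **66** (2002) 024418.
6. E. R. Mucciolo, A. H. Castro Neto and C. Chamon: Phys. Rev. B **69** (2004) 214424.
7. F. J. Dyson, E. H. Lieb and B. Simon: J. Stat. Phys. **18** (1978) 335; E. J. Neves and J. F. Perez: Phys. Lett. A **114** (1986) 331; T. Kennedy, E. H. Lieb and B. S. Shastry: J. Stat. Phys. **53** (1988) 1019.
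8. N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer and E. Khalaf: arXiv:2611.03241.
9. P. Dario and C. Garban: arXiv:2311.16546.
10. OpenAI: *Spontaneous magnetization in the quantum Heisenberg ferromagnet*, preprint (September 2026), github.com/openai/math.
11. OpenAI: *The spherical magnetization law for the three-dimensional quantum Heisenberg ferromagnet*, preprint (October 2026), github.com/openai/math.
12. M. Aizenman and B. Nachtergaele: Commun. Math. Phys. **164** (1994) 17; B. Nachtergaele: *Quasi-state decompositions for quantum spin systems*, in Probability Theory and Mathematical Statistics (Vilnius, 1994).
13. J. Borcea, P. Brändén and T. M. Liggett: J. Amer. Math. Soc. **22** (2009) 521; D. G. Wagner: Bull. Amer. Math. Soc. **48** (2011) 53.
14. J. T. Chayes, L. Chayes and R. Durrett: Probab. Theory Relat. Fields **77** (1988) 307. For the counting of binary trees of defects, see B. Ráth: Electron. Commun. Probab. **20** (2015), no. 3.
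15. H. Kesten: *Percolation Theory for Mathematicians* (Birkhäuser, 1982), Chaps. 5 and 8; Commun. Math. Phys. **109** (1987) 109.
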